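\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title[Boussinesq equations with localized damping]{Global stability for the 2D Boussinesq equations with a localized velocity damping term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a velocity damping supported in an arbitrarily thin set gives global existence and decay near every stable stratification of the two-dimensional inviscid, non-diffusive Boussinesq equations on the torus. In a periodic channel, one strip joining the walls is enough, and small $H^s$ perturbations decay at the optimal rate $t^{-s/3}$. We also find all damping regions in the torus which stabilize the linear stratification against perturbations with the same temperature distribution. They are exactly the open sets which meet every straight line.
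\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper is concerned with the two-dimensional (2D) Boussinesq equations in which the velocity is damped in only a part of the fluid:
\begin{equation}\label{B0}
\left\{
\begin{array}{l}
\p_t u+u\cdot\na u+a(x)u+\na p=\Psi e_2,\\
\p_t\Psi+u\cdot\na\Psi=0,\\
\dv u=0.
\end{array}\right.
\end{equation}
Here $u=(u_1,u_2)$ is the velocity, $p$ is the pressure, $\Psi$ is the temperature and $e_2=(0,1)$. The coefficient $a$ is nonnegative, and we call $\cO=\{a>0\}$ the damping region. Outside $\cO$ the fluid is ideal. Such regions are known as sponge layers in the simulation of stratified flows.

A basic question is how much dissipation a stable stratification needs in order to keep small disturbances smooth for all time. When $a\equiv0$, Elgindi--Widmayer \cite{EW} used dispersion on $\R^2$ to show that perturbations of size $\ep$ of the state $(0,x_2)$ live for a time $\ep^{-4/3}$. Jurja--Widmayer \cite{JW} reached $\ep^{-2}$. In a confined domain the waves cannot disperse to infinity.

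Adhikari--Cao--Wu--Xu \cite{ACWX} constructed small global solutions when both equations are damped, and asked whether the temperature damping can be dropped. Wan \cite{Wan} proved that it can near $(0,x_2)$ on $\R^2$, when $a$ is a positive constant. Castro--C\'ordoba--Lear \cite{CCL} obtained asymptotic stability in a periodic channel. Decay rates and the relaxation limit were studied in \cite{BN,JK,BCP}. Recently Bianchini--Conti \cite{BC} proved stability in $H^s(\T\times\R)$ for all $s>2$ and large constant $a$, with the decay rate $t^{-s/2}$. In all these global results the damping acts at every point, and the energy estimates use it to absorb nonlinear terms.

We prove that the damping can be removed from all of the fluid except a set of arbitrarily small area, and we determine where this set has to lie. Put $\Psi=x_2+\theta$ and $\T=\R/2\pi\mathbb Z$. We study
\begin{equation}\label{B}
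\left\{
\begin{array}{l}
\p_t u+u\cdot\na u+a(x)u+\na p=\theta e_2,\quad (t,x)\in\R^+\times\T^2,\\
\p_t\theta+u\cdot\na\theta=-u_2,\\
\dv u=0,\qquad (u,\theta)|_{t=0}=(u_0,\theta_0),
\end{array}\right.
\end{equation}
with periodic pressure. Initial data are always smooth, with $\dv u_0=0$. Throughout the paper $s\ge6$ is an even integer, and
\begin{equation}\label{flat}
a\ge0,\qquad a^{1/k}\in C^\infty(\T^2)\quad\text{for every integer }k\ge1.
\end{equation}
This condition restricts neither the damping region nor the strength of the damping. Indeed, every open set has the form $\{\varphi>0\}$ with $\varphi\ge0$ smooth, and $a=\nu e^{-1/\varphi}$ satisfies \eqref{flat} for every $\nu>0$.

A \emph{stable profile} is a function $\Theta\in C^\infty(\T)$ with mean zero and $1+\Theta'>0$. It gives the steady solution $(0,\Theta(x_2))$. A \emph{barrier} is a closed curve in $\T^2$ homotopic to $\{0\}\times\T$. Our first result is the following.

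\begin{thm}\label{t1}
Suppose that $\cO$ contains a barrier and meets every vertical line. Let $\Theta$ be a stable profile. There are $\ep_0,C>0$ such that, if
$$\ep:=\|(u_0,\theta_0-\Theta)\|_{H^s}\le\ep_0,$$
then \eqref{B} has a unique global smooth solution. Moreover, there is a stable profile $\Theta_\infty$ such that for all $t\ge0$
\begin{equation}\label{main}
\|(u,\theta-\Theta)(t)\|_{H^s}\le C\ep,\qquad
\|(u,\theta-\Theta_\infty)(t)\|_{L^2}\le C\ep(1+t)^{-s/3}.
\end{equation}
\end{thm}

For example, $\cO$ may be any neighbourhood of one vertical and one horizontal circle. In a channel the horizontal part is not needed. Call the data \emph{symmetric} if $u_{0,1}$ is even in $x_2$ and $u_{0,2},\theta_0$ are odd in $x_2$. When $a$ is even in $x_2$, such data give flows in $\T\times[0,\pi]$ with impermeable walls. This is the class of smooth data considered in \cite{CCL}.

\begin{thm}\label{t2}
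Let $a$ be even in $x_2$ and let $\Theta$ be an odd stable profile. Suppose that $\cO$ contains a path in $\T\times[0,\pi]$ joining the two walls. Then the conclusion of Theorem \ref{t1} holds for symmetric data.

If in addition $\Theta=0$ and $a$ vanishes on a vertical strip, the rate is optimal. There is $c>0$ such that for every $\ep\in(0,\ep_0]$ and $t\ge1$, some symmetric datum of size $\ep$ gives
$$\|(u,\theta-\Theta_\infty)(t)\|_{L^2}\ge c\,\ep\, t^{-s/3}.$$
\end{thm}

For the equilibrium $(0,x_2)$ we obtain a necessary and sufficient condition on $\cO$. Since $\Psi$ is transported, a solution can return to this equilibrium only if
\begin{equation}\label{equi}
\int_{\T^2}F(x_2+\theta_0)\,dx=\int_{\T^2}F(x_2)\,dx\qquad\text{for all }F\in C(\T).
\end{equation}

\begin{thm}\label{t3}
{\rm(i)} If every straight line in $\T^2$ meets $\cO$, then the conclusion of Theorem \ref{t1} holds with $\Theta=\Theta_\infty=0$ for data satisfying \eqref{equi}.

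{\rm(ii)} If some straight line misses $\cO$, then for all $\ep,N>0$ there is a datum with $\theta_0=0$ and $\|u_0\|_{H^s}\le\ep$ whose solution satisfies $\|(u,\theta)(t)\|_{H^s}>N$ at some time of its interval of existence.
\end{thm}

\begin{rem}
To our knowledge, these are the first global stability results for \eqref{B0} in which $a$ may vanish on an open set. The hypothesis of Theorem \ref{t3}(i) is the geometric control condition of Rauch--Taylor \cite{RT} and Bardos--Lebeau--Rauch \cite{BLR}. The closest works on localized damping that we know are those of Christianson--Wang--Wang \cite{CWW}, on a linear model of internal waves with Morse--Smale dynamics, and of Alazard \cite{Al} and Alazard--Marzuola--Wang \cite{AMW}, on energy decay for water waves and their linear models.
\end{rem}

\begin{rem}
We need more derivatives than \cite{BC}, and we do not treat finite energy data on $\R^2$. Theorem \ref{t3}(ii) asserts instability and does not assert blow-up. We do not know the optimal condition on $\cO$ for data which violate \eqref{equi}.
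\end{rem}

The proofs rest on the following points.
\begin{enumerate}
\item[$\bullet$] A wave of frequency $\lambda$ travels at a speed of order at most $\lambda^{-1}$. So the damping is felt only with a loss of derivatives, and it cannot absorb the top order terms. Also, the limiting profile is in general not affine and is bounded only in $H^s$, so commutators with it do not decay. We remove them by commuting the equations with a weighted Laplacian whose weight is transported by the flow.

\item[$\bullet$] We prove a resolvent estimate which loses three derivatives. It is uniform in the time frequency, including the frequencies at which the equation degenerates or changes type. With a barrier it is also uniform in the profile.

\item[$\bullet$] We apply this estimate to the nonlinear solution on the time intervals where the energy drops by a fixed factor. The passage from resolvent estimates to time estimates follows Burq--Zworski \cite{BZ}, and conditions related to \eqref{flat} appear in \cite{BH}. As in \cite{Park,BC}, the energy is measured relative to the monotone rearrangement of the initial temperature.

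\item[$\bullet$] A line which misses $\cO$ carries thin wave beams, which are exact solutions of the undamped equations \cite{TA}. They amplify short waves by shearing or by parametric resonance \cite{Mied,Dr}. We make this rigorous by the geometric optics method of \cite{FV,LH}.
\end{enumerate}

Section \ref{s2} contains a reformulation of \eqref{B} and some lemmas. The energy estimates are in section \ref{s3}, the resolvent estimate in section \ref{s4}, and the decay estimate in section \ref{s5}. Theorems \ref{t1} and \ref{t2} are proved in section \ref{s6}, and Theorem \ref{t3} in section \ref{s7}. The limiting profile is constructed in the appendix.

\medskip
\noindent{\bf Notations.} We write $\|\cdot\|$ for the norm of $L^2(\T^2)$, $(f|g)=\int f\cdot\bar g\,dx$ and $\|f\|_{H^j}=\|(1-\Delta)^{j/2}f\|$. We put
$$\xi^\perp=(-\xi_2,\xi_1),\quad \na^\perp=(-\p_2,\p_1),\quad \omega=\curl u=\p_1u_2-\p_2u_1,\quad D_t=\p_t+u\cdot\na.$$
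The Leray projector is $\mathbb P$. The mean of $f$ in $x_1$ is $P_0f$, its mean over $\T^2$ is $[f]$, and
$$\tilde f=f-P_0f,\qquad Qf=P_0f-[f].$$
Finally, $m=s/2$ and $b=a^{1/(2s)}$, so that $b$ is smooth and $\sqrt a=b^s$.

\section{Preliminaries}\label{s2}

By the usual energy method \cite{MB}, \eqref{B} has a unique maximal smooth solution, which is global if its $H^s$ norm stays bounded. We use the following standard facts; see \cite[Chapter 13]{Tay} and \cite{IKT}.

\begin{lemma}\label{l21}
{\rm(i)} If $k=\sum_i|\alpha_i|$, then
\begin{equation}\label{moser}
\Big\|\prod_i\p^{\alpha_i}f_i\Big\|\le C\sum_i\|f_i\|_{H^k}\prod_{j\ne i}\|f_j\|_{L^\infty}.
\end{equation}
{\rm(ii)} One has
\begin{equation}\label{agmon}
\|f\|_{W^{1,\infty}}\le C\|f\|^{1-2/s}\|f\|_{H^s}^{2/s}.
\end{equation}
{\rm(iii)} If $\|g\|_{H^s}$ is small, then $x\mapsto x+g(x)e_2$ is a diffeomorphism of $\T^2$. Its inverse is $x\mapsto x+g^*(x)e_2$ with $\|g^*\|_{H^s}\le C\|g\|_{H^s}$. Composition with either map is uniformly bounded on $H^j$ for $0\le j\le s$.
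\end{lemma}

We now replace $\theta$ by a vertical displacement. Given a stable profile $\Theta_\infty$, set $\Psi_*(y)=y+\Theta_\infty(y)$ and $n=\Psi_*'$, and define the periodic function $\eta$ by
\begin{equation}\label{eta}
x_2+\theta=\Psi_*(x_2-\eta).
\end{equation}
Since $\Theta_\infty(x_2)e_2$ is the gradient of a periodic function, \eqref{B} is equivalent, with a new pressure, to
\begin{equation}\label{U}
\left\{
\begin{array}{l}
D_tu+au+\na p=-\big(\Psi_*(x_2)-\Psi_*(x_2-\eta)\big)e_2,\\
D_t\eta=u_2,\qquad \dv u=0.
\end{array}\right.
\end{equation}
We shall require, for some constant $K$,
\begin{equation}\label{K}
n\ge K^{-1},\qquad \|n\|_{H^{s-1}(\T)}\le K,
\end{equation}
and
\begin{equation}\label{E}
\int_{\T^2}F(x_2-\eta)\,dx=\int_{\T^2}F(x_2)\,dx\qquad\text{for all }F\in C(\T).
\end{equation}
Condition \eqref{E} is preserved in time, because $D_t(x_2-\eta)=0$. The next lemma is proved in the appendix.

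\begin{lemma}\label{l22}
Let $\Theta$ be a stable profile and $\|\theta_0-\Theta\|_{H^s}\le\ep$, with $\ep$ small. There is a stable profile $\Theta_\infty$ such that \eqref{K} holds, $\eta(0)$ satisfies \eqref{E}, and $\|\eta(0)\|_{H^s}\le C\ep$. If $\theta$ and $\eta$ are related by \eqref{eta} and $\|\eta\|_{H^s}$ is small, then
\begin{equation}\label{back}
\|\theta-\Theta\|_{H^s}\le C(\ep+\|\eta\|_{H^s}),\qquad \|\theta-\Theta_\infty\|\le C\|\eta\|.
\end{equation}
The constants $K$ and $C$ depend only on $\Theta$ and $s$. If $\theta_0=\Theta$, then $\Theta_\infty=\Theta$.
\end{lemma}

Condition \eqref{E} makes $Q\eta$ quadratically small.

\begin{lemma}\label{l23}
If \eqref{E} holds and $\|\na\eta\|_{L^\infty}\le\frac12$, then $\|Q\eta\|\le2\|\na\eta\|_{L^\infty}\|\eta\|$.
\end{lemma}

\begin{proof}
Write the level set $x_2-\eta=z$ as $x_2=z+h(x_1,z)$. A change of variables in \eqref{E} gives $\int F(z)\p_zh\,dx_1dz=0$ for all $F$, so $Qh=0$. Since $h(x_1,z)=\eta(x_1,z+h(x_1,z))$, we have $|h-\eta|\le\|\na\eta\|_{L^\infty}|h|$ pointwise. In particular $|h|\le2|\eta|$. The claim follows from $Q\eta=Q(\eta-h)$.
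\end{proof}

The geometry of $\cO$ enters through two multipliers.

\begin{lemma}\label{l24}
{\rm(i)} Let $\Sigma$ be a compact set of unit vectors such that every line with direction in $\Sigma$ meets $\cO$. There are real functions $\chi_d$, $d\in\Sigma$, bounded in $C^\infty(\T^2)$, such that
\begin{equation}\label{line}
\|\phi\|^2\le C\|\sqrt a\,\phi\|^2+2|(d\cdot\na\phi\,|\,\chi_d\phi)|
\end{equation}
for all smooth complex $\phi$. Consequently
\begin{equation}\label{poin}
\|\phi\|\le C\big(\|\sqrt a\,\phi\|+\|d\cdot\na\phi\|\big).
\end{equation}
{\rm(ii)} If $\cO$ contains a barrier, there is a real $\chi\in C^\infty(\T^2)$ with $|\na\chi-e_1|\le Ca$.
\end{lemma}

\begin{proof}
(i) By compactness there are $R,c>0$ with $\int_0^Ra(x+yd)\,dy\ge c$ for all $x\in\T^2$ and $d\in\Sigma$. Put
$$\chi_d(x)=c^{-1}\int_0^R(R-y)\,a(x+yd)\,dy.$$
Then $d\cdot\na\chi_d\ge1-c^{-1}Ra$. Multiply by $|\phi|^2$ and integrate by parts.

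(ii) As $\cO$ is open, we may take the barrier smooth, with a lift $\Gamma:[0,1]\to\R^2$ such that $\Gamma(1)-\Gamma(0)=2\pi e_2$. Let $\varrho\in C^\infty(\T^2)$ have integral one and support so close to $0$ that
$$Z(x)=2\pi\int_0^1\varrho(x-\Gamma(y))\,\Gamma'(y)\,dy$$
has compact support in $\cO$. Then $\dv Z=0$ and $[Z]=e_2$. Hence $e_2-Z=\na^\perp\chi$ with $\chi$ periodic, and $|\na\chi-e_1|=|Z|\le Ca$.
\end{proof}

\section{Energy estimates}\label{s3}

Let $U=(u,\eta)$ be a smooth solution of \eqref{U} on $[0,T]$, and assume \eqref{K} and
\begin{equation}\label{boot}
M(T):=\Big(\sup_{0\le t\le T}\|U\|_{H^s}^2+\int_0^T\|\sqrt a\,u\|_{H^s}^2\,dt\Big)^{1/2}\le M_0,
\end{equation}
where $M_0$ is small. In sections \ref{s3}--\ref{s5}, $M_0$ and all other constants depend only on $a$, $s$ and $K$.

With $\sigma=x_2-\eta$, define
$$E(t)=\int_{\T^2}\Big(|u|^2+2\int_0^\eta\big(\Psi_*(\sigma+y)-\Psi_*(\sigma)\big)\,dy\Big)dx.$$
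Since $D_t\sigma=0$, the material derivative of the inner integral is $(\Psi_*(x_2)-\Psi_*(\sigma))u_2$. Therefore
\begin{equation}\label{en}
E(t)\approx\|U(t)\|^2,\qquad \ddt E=-2\|\sqrt a\,u\|^2.
\end{equation}
At the top order we have the following bound.

\begin{lemma}\label{l31}
Under \eqref{K} and \eqref{boot},
\begin{equation}\label{top}
M(T)^2\le C\|U(0)\|_{H^s}^2+CM(T)\int_0^T\|U\|_{W^{1,\infty}}\,dt.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=(1/n)(\sigma)$ and $r_1=-(1/n)'(\sigma)$. Then
$$D_tr=0,\qquad \p_1r=r_1\p_1\eta,\qquad r\approx1.$$
Lemma \ref{l21}(iii) and the embeddings of $H^{s-1}(\T)$ and $H^s(\T^2)$ into $W^{s-2,\infty}$ give
\begin{equation}\label{r}
\|r\|_{H^{s-1}}+\|r\|_{W^{s-2,\infty}}+\|r_1\|_{H^{s-2}}\le C.
\end{equation}
Define
$$L=r\Delta,\qquad \cD w=\na^\perp L^{m-1}(r\curl w),$$
$$q=L^{m-1}(r\omega),\qquad v=\na^\perp q=\cD u,\qquad \vartheta=L^m\eta,$$
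and
$$\mathcal E=\int_{\T^2}\big(|v|^2+r^{-1}\vartheta^2\big)dx.$$
We can write $\cD=\sum_{1\le|\beta|\le s}c_\beta\p^\beta$, where the entries of $c_\beta$ are sums of products of derivatives of $r$ of total order $s-|\beta|$. By \eqref{r} and \eqref{moser},
\begin{equation}\label{c}
\|c_\beta\|_{L^\infty}\le C\quad(|\beta|\ge2),\qquad \|c_\beta\|\le C\quad(|\beta|=1).
\end{equation}
Since $\na^\perp\omega=\Delta u$, the part of $v$ of order $s$ is $r^m\Delta^mu$. Likewise, that of $\vartheta$ is $r^m\Delta^m\eta$. The other terms are bounded in $L^2$ by $C\|U\|_{H^{s-1}}$, so interpolation gives
\begin{equation}\label{equiv}
\mathcal E+\|U\|^2\approx\|U\|_{H^s}^2.
\end{equation}

\medskip\noindent
{\bf $\bullet$ The transport and buoyancy terms.}
The vorticity satisfies
$$rD_t\omega=-r\curl(au)-\p_1\eta,$$
and $Lu_2=r\p_1\omega$. Hence
\begin{equation}\label{good}
D_tv=-\cD(au)-\na^\perp\p_1L^{m-1}\eta+R_1,\qquad D_t\vartheta=\p_1q+R_2,
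\end{equation}
where
\begin{align*}
R_1&=[D_t,\na^\perp L^{m-1}r]\,\omega+[\p_1,\na^\perp L^{m-1}]\,\eta,\\
R_2&=[D_t,L^m]\,\eta-[\p_1,L^{m-1}r]\,\omega.
\end{align*}
Because $D_tr=0$, a commutator with $D_t$ is a sum of terms in which one derivative $\p_j$ is replaced by $-\p_ju\cdot\na$. After expansion, each term is a product in which $s-1$ derivatives are distributed among copies of $r$ and two components of $\na U$. A commutator with $\p_1$ replaces one factor $r$ by $r_1\p_1\eta$. In each of its terms, $s-2$ derivatives are distributed among $r_1$, copies of $r$ and two components of $\na U$. So \eqref{moser} and \eqref{r} give
$$\|R_1\|+\|R_2\|\le C\|\na U\|_{L^\infty}\big(\|U\|_{H^s}+\|\na U\|_{L^\infty}\big)\le C\|\na U\|_{L^\infty}.$$
The linear coupling terms cancel exactly, since
$$(\na^\perp\p_1L^{m-1}\eta\,|\,\na^\perp q)=(\Delta L^{m-1}\eta\,|\,\p_1q)=(r^{-1}\vartheta\,|\,\p_1q).$$
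Using $D_tr=0$ once more, we obtain from \eqref{good}
\begin{equation}\label{dE}
\frac12\ddt\mathcal E+\|b^sv\|^2\le|([\cD,a]u\,|\,v)|+C\|U\|_{W^{1,\infty}}\|U\|_{H^s}.
\end{equation}

\medskip\noindent
{\bf $\bullet$ The damping term.}
Let $X_j=\|b^j\na^ju\|$ and $X'=\sum_{j<s}X_j$. Integration by parts gives
$$X_j^2\le CX_{j-1}(X_j+X_{j+1}),\qquad 1\le j<s.$$
By Young's inequality and induction on $j$, we get $X_j\le\kappa X_{j+1}+C_\kappa X_0$ for every $\kappa>0$. Thus
\begin{equation}\label{X1}
X'\le\kappa X_s+C_\kappa\|u\|\qquad\text{for every }\kappa>0.
\end{equation}
We have $|\p^\alpha b^k|\le Cb^{k-|\alpha|}$ for $|\alpha|\le k$. Apply the identity $\|\na^sf\|=\|\Delta^mf\|$ to $f=b^su$, and then use \eqref{c}. This gives
\begin{equation}\label{X2}
X_s\le\|b^s\Delta^mu\|+CX'\le C\big(\|b^sv\|+X'+\|\na u\|_{L^\infty}\big).
\end{equation}
From \eqref{X1} and \eqref{X2},
\begin{equation}\label{X3}
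\begin{aligned}
&\|\sqrt a\,u\|_{H^s}\le C(X_s+X')\le C\big(\|b^sv\|+\|u\|_{W^{1,\infty}}\big),\\
&X'\le\kappa\|b^sv\|+C_\kappa\|u\|_{W^{1,\infty}}\qquad\text{for every }\kappa>0.
\end{aligned}
\end{equation}
Since $a=b^{2s}$, for $|\beta|\le s$ we have
$$|[\p^\beta,a]u|\le Cb^s\sum_{j<|\beta|}b^j|\na^ju|.$$
Therefore \eqref{c} and \eqref{X3} yield
$$|([\cD,a]u\,|\,v)|\le C\|b^sv\|\big(X'+\|u\|_{L^\infty}\big)\le\tfrac12\|b^sv\|^2+C\|u\|_{W^{1,\infty}}^2.$$
Insert this in \eqref{dE} and use the first line of \eqref{X3}:
$$\ddt\mathcal E+c\|\sqrt a\,u\|_{H^s}^2\le C\|U\|_{W^{1,\infty}}\|U\|_{H^s}.$$
Integration in time, \eqref{en} and \eqref{equiv} give \eqref{top}.
\end{proof}

\section{Spectral analysis}\label{s4}

For $\tau\in\R$ we consider smooth complex solutions $V=(u,\eta)$, $p$ of
\begin{equation}\label{res}
\left\{
\begin{array}{l}
i\tau u+au+\na p+n(x_2)\eta e_2=f,\\
i\tau\eta-u_2=g,\qquad \dv u=0
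\end{array}\right.
\end{equation}
on $\T^2$. We assume \eqref{K} and one of the following:
\begin{enumerate}
\item[(H1)] $\cO$ contains a barrier and meets every vertical line;
\item[(H2)] $\cO$ contains a barrier and $u_2$ is odd in $x_2$;
\item[(H3)] $\cO$ meets every line and $n\equiv1$.
\end{enumerate}

\begin{lemma}\label{l41}
Let $\delta=\|f\|+\|g\|+\|Q\eta\|$ and $Y_j=Y_j(u)=\sum_{k\le j}\|\sqrt a\,\na^ku\|$. Then
\begin{equation}\label{resest}
\|V\|^2\le C\cR,\qquad \cR:=\delta\|V\|_{H^3}+Y_0Y_3+Y_1^2+Y_0\|V\|_{H^1},
\end{equation}
with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
Applying $\mathbb P$ to the first equation, we find $|\tau|\|V\|\le C\|V\|+\delta$. This proves \eqref{resest} for large $|\tau|$, so we may assume $|\tau|\le C$. Eliminating $\eta$ gives
\begin{equation}\label{second}
-\tau^2u+nu_2e_2+\na(i\tau p)=G:=i\tau(f-au)-nge_2.
\end{equation}
If $P$ is a differential operator of order at most three with bounded coefficients, then
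\begin{equation}\label{G}
|(G|Pu)|\le C\big(\delta\|u\|_{H^3}+Y_0Y_3\big)\le C\cR.
\end{equation}
Pairing \eqref{second} with $\p_1^2u$, we get
\begin{equation}\label{minus}
\Big|\int\tau^2|\p_1u_1|^2-(n-\tau^2)|\p_1u_2|^2\,dx\Big|\le C\cR.
\end{equation}
The curl of \eqref{second} is
\begin{equation}\label{L}
\mathcal Lu:=(n-\tau^2)\p_1u_2+\tau^2\p_2u_1=\curl G.
\end{equation}
The main step is the estimate
\begin{equation}\label{key}
\|\p_1u_1\|^2=\|\p_2u_2\|^2\le C\cR.
\end{equation}

\medskip\noindent
{\bf Case 1: $\cO$ contains a barrier.}
Every divergence free field $w$ satisfies
$$2\re(\bar w_2\,\mathcal Lw)=\p_1\big(\tau^2|w_1|^2+(n-\tau^2)|w_2|^2\big)+2\tau^2\p_2\re(w_1\bar w_2).$$
Integrate this against the function $\chi$ of Lemma \ref{l24}(ii):
\begin{equation}\label{plus}
\Big|\int\tau^2|w_1|^2+(n-\tau^2)|w_2|^2\,dx\Big|\le C\|\sqrt a\,w\|^2+2|(\mathcal Lw\,|\,\chi w_2)|.
\end{equation}
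Take $w=\p_1u$, so that $\mathcal Lw=\p_1\curl G$. After two integrations by parts, \eqref{G} bounds the right side of \eqref{plus} by $C\cR$. Combining this with \eqref{minus}, we find
$$\tau^2\|\p_1u_1\|^2+\Big|\int(n-\tau^2)|\p_1u_2|^2\,dx\Big|\le C\cR.$$
This gives \eqref{key} if $\tau^2\ge(2K)^{-1}$. Otherwise $n-\tau^2\ge(2K)^{-1}$, and it gives $\|\p_1u_2\|^2\le C\cR$. We then take $w=\p_2u$ in \eqref{plus}. Since $\mathcal Lw=\p_2\curl G-n'\p_1u_2$, we obtain
$$(2K)^{-1}\|\p_2u_2\|^2\le C\cR+C\|\p_1u_2\|\|\p_2u_2\|,$$
and \eqref{key} follows again.

\medskip\noindent
{\bf Case 2: (H3) holds.}
If $|\tau|\ge1$, then \eqref{key} follows from \eqref{minus}. If $|\tau|<1$, put
$$\kappa=\sqrt{1-\tau^2},\qquad d_\pm=(\pm\kappa,\tau),\qquad \phi_\pm=\tau u_1\pm\kappa u_2.$$
By \eqref{L} and $\dv u=0$, we have $d_\pm\cdot\na\phi_\pm=\curl G$. Apply \eqref{line} to $\p_j\phi_\pm$, with $\Sigma$ the whole unit circle, and use \eqref{G}. This gives $\|\na\phi_\pm\|^2\le C\cR$. Hence
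$$\|\p_1u_1\|^2=\tau^2\|\p_1u_1\|^2+\kappa^2\|\p_2u_2\|^2\le\tfrac12\big(\|\na\phi_+\|^2+\|\na\phi_-\|^2\big)\le C\cR.$$

\medskip\noindent
{\bf $\bullet$ The estimate of $u$.}
In all cases every horizontal line meets $\cO$. So \eqref{poin} and \eqref{key} give $\|u_1\|^2\le C\cR$. Under (H1) or (H3), the same argument with $d=e_2$ gives $\|u_2\|^2\le C\cR$. Under (H2) we use $\|u_2\|\le\|\p_2u_2\|$ instead.

\medskip\noindent
{\bf $\bullet$ The estimate of $\eta$.}
Let $J\phi=\na^\perp\p_1^{-1}\tilde\phi$. This field is divergence free and its second component is $\tilde\phi$. Moreover $Ju_2=\tilde u$, and both $J$ and its adjoint map $H^1$ to $L^2$. Pair the first equation of \eqref{res} with $J\eta$ and use the second:
$$\int n|\tilde\eta|^2\,dx=\|\tilde u\|^2+(u|Jg)+(f-au\,|\,J\eta)\le C\cR.$$
Finally, the mean of the vertical momentum equation is
$$i\tau[u_2]+[au_2]+[\eta]+[nQ\eta]=[f_2],$$
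because $[n]=1$. Hence $\|P_0\eta\|\le C(\|u\|+\delta)$, which implies $\|P_0\eta\|^2\le C(\|u\|^2+\delta\|V\|)\le C\cR$.
\end{proof}

\section{The estimate of $\int_0^T\|U\|_{W^{1,\infty}}dt$}\label{s5}

We now apply Lemma \ref{l41} to the nonlinear solution.

\begin{lemma}\label{l51}
Let $U$ be a smooth solution of \eqref{U} on $[0,T]$. Assume \eqref{K}, \eqref{E}, \eqref{boot} and one of {\rm(H1)--(H3)}. Write $M=M(T)$. If $M_0$ is small enough, then
\begin{equation}\label{decay}
\|U(t)\|\le CMt^{-s/3}\qquad(0<t\le T),
\end{equation}
and
\begin{equation}\label{integral}
\int_0^T\|U\|_{W^{1,\infty}}\,dt\le CM^{5/s}\|U(0)\|^{1-5/s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I\subset[0,T]$ be an interval of length $\ell>0$ on which $\rho\le E^{1/2}\le2\rho$, for some $\rho>0$. We claim that
\begin{equation}\label{length}
\ell\le C(M/\rho)^{3/s}.
\end{equation}
Put $\lambda=\Lambda(M/\rho)^{1/s}$, where $\Lambda\geq1$ is a large constant to be chosen. Until then no constant depends on $\Lambda$. Since $\rho\le CM$, we have $\lambda\ge c\Lambda\ge1$. By \eqref{en}, $\|\sqrt a\,u\|_{L^2(I;L^2)}\le C\rho$. Interpolation with \eqref{boot} gives, for $0\le j\le3$,
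\begin{equation}\label{scale}
\|U\|_{L^\infty(I;H^j)}+\|\sqrt a\,u\|_{L^2(I;H^j)}\le C\lambda^j\rho,\qquad
\|U\|_{L^\infty(I;W^{1,\infty})}\le C\lambda^2\rho.
\end{equation}
For $k\le3$ we have $|\na^k\sqrt a|\le Cb^{s-k}\le C\lambda^k(\sqrt a+\lambda^{-s})$. Leibniz' rule then gives
$$\|\sqrt a\,\na^ju\|\le\|\sqrt a\,u\|_{H^j}+C\sum_{k<j}\lambda^{j-k}\big(\|\sqrt a\,\na^ku\|+\lambda^{-s}\|\na^ku\|\big).$$
By induction on $j$,
\begin{equation}\label{Y}
\|Y_j(u)\|_{L^2(I)}\le C\lambda^j\rho\,(1+\ell^{1/2}\lambda^{-s}),\qquad 0\le j\le3.
\end{equation}

Choose $\phi\in C_c^\infty(I)$ with $0\le\phi\le1$, $|\phi'|\le C/\ell$, and $\phi=1$ on the middle third of $I$. The Fourier transform in time $V(\tau)$ of $\phi U$ solves \eqref{res}. Its right side $(f,g)$ is the transform of $\phi'U-\phi\mathcal N$, where
$$\mathcal N=\Big(u\cdot\na u+\big(\Psi_*(x_2)-\Psi_*(x_2-\eta)-n(x_2)\eta\big)e_2,\ u\cdot\na\eta\Big).$$
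By Taylor's formula, Lemma \ref{l23} and \eqref{scale}, we have on $I$
$$\|\mathcal N\|+\|Q\eta\|\le C\|U\|_{W^{1,\infty}}\|U\|\le C\lambda^2\rho^2.$$
Plancherel's theorem therefore gives
$$\|\delta\|_{L^2_\tau}\le C\big(\ell^{-1/2}\rho+\ell^{1/2}\lambda^2\rho^2\big),\qquad
\|V\|_{L^2_\tau(H^j)}\le C\ell^{1/2}\lambda^j\rho,$$
and $\|V\|_{L^2_\tau(L^2)}^2\ge c\ell\rho^2$. It also transfers \eqref{Y} to $V$. Integrate \eqref{resest} in $\tau$, use the Cauchy--Schwarz inequality, and divide by $\rho^2$:
$$\ell\le C\big(\lambda^3+\ell^{1/2}\lambda\big)+C\ell\big(\lambda^{3-2s}+\lambda^5\rho\big).$$
Fix $\Lambda$ so large that $C\lambda^{3-2s}\le\frac14$. Since $\lambda^5\rho\le\lambda^s\rho\le\Lambda^sM_0$, we can then fix $M_0$ so that $C\lambda^5\rho\le\frac14$. It follows that $\ell\le C\lambda^3$, which is \eqref{length}.

Suppose that $E(t)>0$. As $E$ is nonincreasing, $[0,t]$ is covered by intervals of the above kind, one for each $\rho=2^jE(t)^{1/2}$, $j\ge0$. Summing \eqref{length} gives $t\le C(M/E(t)^{1/2})^{3/s}$. This proves \eqref{decay}.

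For \eqref{integral} we may assume $U(0)\ne0$. Set $t_0=(M/\|U(0)\|)^{3/s}$. By \eqref{en} and \eqref{decay}, $\|U(t)\|\le CM\max\{t,t_0\}^{-s/3}$. Since $s>5$, \eqref{agmon} yields
$$\int_0^T\|U\|_{W^{1,\infty}}\,dt\le CM\int_0^\infty\max\{t,t_0\}^{-(s-2)/3}\,dt\le CMt_0^{-(s-5)/3},$$
which is \eqref{integral}.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s6}

\subsection{Global existence and decay}\label{s61}
Consider a solution of \eqref{U} satisfying \eqref{K}, \eqref{E} and one of (H1)--(H3). Put $\ep_1=\|U(0)\|_{H^s}$. As long as $M(T)\le M_0$, Lemmas \ref{l31} and \ref{l51} give
$$M(T)^2\le C\ep_1^2+CM(T)^{1+5/s}\ep_1^{1-5/s}.$$
The exponent $1+5/s$ is less than $2$, so Young's inequality yields $M(T)\le C_1\ep_1$. The function $M(T)$ is continuous and $M(0)=\ep_1$. If $C_1\ep_1<M_0$, this bound therefore holds on the whole interval of existence. Hence the solution is global, and by \eqref{decay}
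\begin{equation}\label{final}
\|U(t)\|_{H^s}\le C\ep_1,\qquad \|U(t)\|\le C\ep_1(1+t)^{-s/3}.
\end{equation}

In Theorem \ref{t1}, (H1) holds. We choose $\Theta_\infty$ by Lemma \ref{l22}, and \eqref{main} follows from \eqref{final} and \eqref{back}.

In Theorem \ref{t2}, the path and its reflection in $x_2=0$ form a barrier in $\cO$. The solution stays symmetric by uniqueness. So (H2) holds, and the same argument applies.

\subsection{Optimality of the rate}
Let $\Theta=0$, and let $a=0$ on $I_0\times\T$ for an open interval $I_0$. Take a real $\varphi\in C_c^\infty(I_0)$, $\varphi\neq0$, and a large integer $k$. Set
$$\psi=\varphi(x_1)e^{ikx_1}\sin x_2,\qquad \tau=\frac{k}{\sqrt{k^2+1}},\qquad
W=e^{i\tau t}\Big(\na^\perp\psi,\frac{\p_1\psi}{i\tau}\Big).$$
Then $\|W\|\approx k$ and $aW=0$. The operator $\mathcal A(u,\eta)=(-\mathbb P(\eta e_2),u_2)$ is skew-adjoint on pairs with $\dv u=0$. The second component of $\p_tW-\mathcal AW$ vanishes. The first is divergence free, has mean zero, and has curl
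$$\frac{e^{i\tau t}}{i\tau}\big(\p_1^2\psi-\tau^2\Delta\psi\big)
=\frac{e^{i\tau t}}{i\tau(k^2+1)}\,(2ik\varphi'+\varphi'')e^{ikx_1}\sin x_2.$$
The $H^{-1}$ norm of this function is $O(k^{-2})$. Thus $\|\p_tW-\mathcal AW\|\le Ck^{-2}$.

Let $\theta_0=0$, and let $u_0$ be the positive multiple of $\re\na^\perp\psi$ with $\|u_0\|_{H^s}=\ep$. This datum is symmetric, $\Theta_\infty=0$ and $\eta=-\theta$. Also
$$\|u_0\|\approx\ep k^{-s},\qquad |(U(0)|W(0))|\ge ck\|u_0\|.$$
By \eqref{en}, \eqref{final} and \eqref{agmon}, we have $\|U\|\le\|u_0\|$ and $\|U\|_{W^{1,\infty}}\le C\ep k^{2-s}\le Ck^{-3}$. Hence
$$\Big|\ddt(U|W)\Big|\le\|U\|\|\p_tW-\mathcal AW\|+\|u\cdot\na U\|\|W\|\le Ck^{-2}\|u_0\|.$$
It follows that $\|U(t)\|\ge c\,\ep k^{-s}$ for $t\le c'k^3$. Given $t\ge1$, choose a sufficiently large $k\approx t^{1/3}$. This completes the proof of Theorem \ref{t2}. \qed

\section{Proof of Theorem \ref{t3}}\label{s7}

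For (i), take $\Theta_\infty=0$ and $\eta=-\theta$. Then \eqref{equi} is \eqref{E} and (H3) holds, so subsection \ref{s61} applies.

We prove (ii) by contradiction, and in this section we write $U=(u,\theta)$. Suppose that there are $\ep,N>0$ with the following property:
\begin{equation}\label{contra}
\text{if $\theta_0=0$ and $\|u_0\|_{H^s}\le2\ep$, then $U$ is global and $\sup_t\|U(t)\|_{H^s}\le N$.}
\end{equation}
We shall use the $L^2$ stability estimate twice. If $U$ solves \eqref{B}, and $U^{\rm ap}$ has a divergence free velocity and solves \eqref{B} up to an error $\mathcal F$, then
\begin{equation}\label{L2}
\ddt\|U-U^{\rm ap}\|\le C\|\na U^{\rm ap}\|_{L^\infty}\|U-U^{\rm ap}\|+\|\mathcal F\|.
\end{equation}
Indeed, the linear coupling is skew-symmetric and the damping has a good sign.

\subsection{A bound on the growth of short waves}
Fix a solution with $\theta_0=0$ and $\|u_0\|_{H^s}\le\ep$, a point $x_0$ and a unit vector $\xi^0$. Write $(\na u)_{ij}=\p_ju_i$. Along the particle path $X(t)$ starting at $x_0$, solve
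\begin{equation}\label{amp}
\dot\xi=-(\na u)^T\xi,\qquad \dot A+aA=\xi_1B,\qquad \dot B=-\frac{\xi_1^0}{|\xi|^2}A,
\end{equation}
with $(\xi,A,B)(0)=(\xi^0,1,0)$.

\begin{lemma}\label{l71}
If \eqref{contra} holds, then for all $t\ge0$
$$\mathcal G(t,x_0):=|\xi|^{s-1}\big(A^2+|\xi|^2B^2\big)^{1/2}\le4N/\ep.$$
\end{lemma}

\begin{proof}
Let $\varphi$ be real and smooth, supported in a small disc around $x_0$, with $\|\varphi\|=1$. On the image of this disc under the flow, define $S$ by $D_tS=0$ and $S(0,x)=\xi^0\cdot x$. Then $\xi=\na S$ solves the first equation of \eqref{amp} along each particle path, and never vanishes. Let the functions $A(t,x)$, $B(t,x)$ solve the other two equations, with initial values $(\varphi,0)$. Put $w=A\xi^\perp/|\xi|^2$.

Since $\dv u=0$, we have $D_t\xi^\perp=(\na u)\xi^\perp$. Hence $\xi^\perp\cdot(e_2+\na\theta)$ is constant along particle paths, and equals $\xi_1^0$. Using also $\xi^\perp\cdot w=A$ and the fact that $w$ is parallel to $\xi^\perp$, we get
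\begin{align*}
&D_tB+w\cdot(e_2+\na\theta)=0,\\
&\xi^\perp\cdot\big(D_tw+w\cdot\na u+aw-Be_2\big)=D_tA+aA-\xi_1B=0.
\end{align*}
So the vector in the last parentheses equals $\Pi\xi$ for a smooth function $\Pi$. For large $\lambda$ set
$$u'=\ep\lambda^{-s-1}\na^\perp\big(A|\xi|^{-2}\sin\lambda S\big),\qquad
\theta'=\ep\lambda^{-s}B\cos\lambda S,$$
and add $-\ep\lambda^{-s-1}\Pi\sin\lambda S$ to the pressure. On any fixed time interval,
$$(u',\theta')=\ep\lambda^{-s}(w,B)\cos\lambda S+O(\lambda^{-s-1}).$$
Because $D_tS=0$, the pair $U+(u',\theta')$ solves \eqref{B} up to an error $O(\lambda^{-s-1})$.

We have $\|u'(0)\|_{H^s}\to\ep/\sqrt2$ as $\lambda\to\infty$. Thus \eqref{contra} applies to the solution $U_\lambda$ with datum $(u_0+u'(0),0)$. By \eqref{L2},
$$U_\lambda-U=\ep\lambda^{-s}(w,B)\cos\lambda S+O_{L^2}(\lambda^{-s-1}).$$
Fix $t$ and put $H=|\xi|^s(w,B)$. As $\lambda\to\infty$,
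$$2N\|H\|\ge\big|\big(U_\lambda-U\,\big|\,\Delta^m(H\cos\lambda S)\big)\big|\longrightarrow\frac\ep2\|H\|^2.$$
The flow preserves area, so $\int\varphi(x)^2\mathcal G(t,x)^2dx=\|H\|^2\le(4N/\ep)^2$. Now let the support of $\varphi$ shrink to $x_0$.
\end{proof}

\subsection{A thin beam}
Suppose that the line $x_0+\R d$ misses $\cO$, where $|d|=1$ and $d_2\ge0$. If it is dense in $\T^2$, then $a\equiv0$ and we may use any other line. So we assume that it is closed. Then $z=d^\perp\cdot(x-x_0)$ is well defined near it. Let $F\in C_c^\infty(-1,1)$ be odd with $F'(0)=1$. For small $h>0$, put $\mu=h^s$ and
$$u^h=\mu hF(z/h)\cos(d_2t)\,d,\qquad \theta^h=-\mu hF(z/h)\sin(d_2t).$$
The transport terms vanish for $U^h=(u^h,\theta^h)$, and
$$\p_t\theta^h=-u_2^h,\qquad \theta^he_2-\p_tu^h=d_1\theta^hd^\perp.$$
The last field is a periodic gradient because $\int F=0$. Thus $U^h$ solves \eqref{B} up to the error $au^h$. By \eqref{flat} this error is $O(h^\infty)$, that is, $O(h^k)$ for every $k$. Moreover $\|U^h\|_{H^s}\le Ch$ and $\|\na U^h\|_{L^\infty}\le C\mu$.

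Let $U$ be the solution with datum $(u^h(0),0)$. Lemma \ref{l71} applies to it for small $h$. Fix $R>1$ and consider $0\le t\le R/\mu$. Implicit constants may now depend on $R$, $N$ and $d$, but not on $h$. By \eqref{L2}, $\|U-U^h\|=O(h^\infty)$. Then \eqref{contra} and \eqref{agmon} give $\|U-U^h\|_{W^{1,\infty}}=O(h^\infty)$. As $u^h(t,x_0)=0$, Gronwall's inequality gives $X(t)=x_0+O(h^\infty)$. Along this path $a=O(h^\infty)$ and
$$\dot\xi=-\mu\cos(d_2t)(d\cdot\xi)\,d^\perp+O(h^\infty)|\xi|.$$
Consequently
\begin{equation}\label{xi}
\xi(t)=\xi^0-\mu(d\cdot\xi^0)\Big(\int_0^t\cos(d_2y)\,dy\Big)d^\perp+O(h^\infty).
\end{equation}

\medskip\noindent
{\bf Case 1: $d_2=0$.}
Take $d=\xi^0=e_1$, so that $\xi=(1,-\mu t)+O(h^\infty)$. By \eqref{amp}, the function $Z=A^2+(1+\mu^2t^2)B^2$ satisfies
$$\dot Z=2\mu^2tB^2+O(h^\infty)Z,\qquad Z(0)=1.$$
Hence $\mathcal G(R/\mu,x_0)\ge\frac12R^{s-1}$ for small $h$.

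\medskip\noindent
{\bf Case 2: $d_2>0$.}
We choose a short wave with half the time frequency of the beam:
$$\xi^0=\Big(\frac{d_2}2,-\sqrt{1-\frac{d_2^2}4}\Big),\qquad \alpha=d\cdot\xi^0,\qquad \beta=d^\perp\cdot\xi^0.$$
Then $\alpha\le d_2(1-\sqrt3)/2<0$. Since $\alpha^2+\beta^2=1$, the number $\gamma=-\alpha(1-\beta)/4$ is positive. By \eqref{xi},
$$\xi_1=\frac{d_2}2+\mu\alpha\sin(d_2t)+O(\mu^2),\qquad
\frac{\xi_1^0}{|\xi|^2}=\frac{d_2}2+\mu\alpha\beta\sin(d_2t)+O(\mu^2).$$
So $Z=e^{id_2t/2}(A+iB)$ satisfies $Z(0)=1$ and
$$\dot Z=-\frac{i\mu\alpha}2\sin(d_2t)\Big((1+\beta)Z-(1-\beta)e^{id_2t}\bar Z\Big)+O(\mu^2)|Z|.$$
Gronwall's inequality gives $Z=O(1)$ and $\dot Z=O(\mu)$ on $[0,R/\mu]$. The time means of $\sin(d_2t)$ and $e^{id_2t}\sin(d_2t)$ are $0$ and $i/2$. Integrating the oscillating parts by parts, we obtain
$$Z(t)=1+\mu\gamma\int_0^t\bar Z(y)\,dy+O(\mu).$$
Thus $Z(t)=e^{\gamma\mu t}+O(\mu)$, and $\mathcal G(R/\mu,x_0)\ge\frac12e^{\gamma R}$ for small $h$.

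\medskip
In both cases, taking first $R$ large and then $h$ small contradicts Lemma \ref{l71}. So \eqref{contra} is false, and Theorem \ref{t3} is proved. \qed

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{l22}]
Let $\Psi^0(y)=y+\Theta(y)$, a fixed smooth diffeomorphism of $\R$. Define $\zeta$ by $x_2+\theta_0=\Psi^0(x_2-\zeta)$. Then $\zeta$ is a smooth function of $x_2$ and $\theta_0-\Theta$ which vanishes with the second argument. Hence $\|\zeta\|_{H^s}\le C\ep$. By Lemma \ref{l21}(iii), the relation $x_2-\zeta=z$ is equivalent to $x_2=z+k(x_1,z)$, with $\|k\|_{H^s}\le C\ep$. For $c\in\R$ put
$$\gamma(z)=z+(P_0k)(z)+c,\qquad \Psi_*=\Psi^0\circ\gamma^{-1},\qquad \Theta_\infty(y)=\Psi_*(y)-y.$$
For $c=0$ the mean of $\Theta_\infty$ is $O(\ep)$. The parameter $c$ translates $\Psi_*$ and lowers this mean by $c$. We choose $c=O(\ep)$ so that the mean vanishes. Then
$$\|\gamma^{-1}-{\rm id}\|_{H^s}+\|\Theta_\infty-\Theta\|_{H^s}\le C\ep,$$
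which gives \eqref{K}. If $\theta_0=\Theta$, then $\gamma={\rm id}$.

By \eqref{eta}, $x_2-\eta(0)=\gamma(x_2-\zeta)$. Thus $\eta(0)=\zeta-(P_0k)(x_2-\zeta)-c$, and $\|\eta(0)\|_{H^s}\le C\ep$. For $F\in C(\T)$,
\begin{align*}
\int_{\T^2}F(x_2-\eta(0))\,dx&=\int_{\T^2}F(\gamma(z))(1+\p_zk)\,dx_1dz\\
&=2\pi\int_\T F(\gamma)\gamma'\,dz=2\pi\int_\T F\,dz,
\end{align*}
which is \eqref{E}. Finally, if \eqref{eta} holds, then
$$\theta-\Theta=\Psi^0(x_2+g)-\Psi^0(x_2),\qquad g=-\eta+(\gamma^{-1}-{\rm id})(x_2-\eta).$$
Lemma \ref{l21}(iii) gives $\|g\|_{H^s}\le C(\ep+\|\eta\|_{H^s})$, and the first bound in \eqref{back} follows. The second holds because $\Psi_*$ is uniformly Lipschitz.
\end{proof}

\end{document}
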